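\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}

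\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Khintchine--Groshev on fractals]{Effective equidistribution of fractal matrices and the Khintchine--Groshev theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Khintchine--Groshev theorem, and Schmidt's counting formula with a power-saving error, for $m$ linear forms in $n$ variables whose matrix is drawn from a fractal measure. The result holds with weights when the entries are independent and each has an arbitrary non-atomic self-similar law. It holds without weights for the measures of Simmons and Weiss generated by finitely many contractions. Such a dichotomy was known for vectors but not for matrices. We first obtain exponential equidistribution along the equal-weight flow, from every base point. For independent entries we then carry it to the whole expanding cone by the cone upgrade of Aggarwal and Gorodnik.
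\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M$ be the space of real $m\times n$ matrices. Fix positive numbers $w_1,\dots,w_n$ with sum $1$, and put $\|q\|_\bw=\max_j|q_j|^{1/w_j}$. Given $\theta\in\M$ and a tuple $\Psi=(\psi_1,\dots,\psi_m)$ of non-increasing functions $[1,\infty)\to(0,1)$, we study the inequalities
\begin{equation}\label{eq:system}
|(\theta q+p)_i|\le\psi_i(\|q\|_\bw)\quad(1\le i\le m),\qquad (p,q)\in\Z^m\times(\Z^n\setminus\{0\}).
\end{equation}
Write $\psi=\psi_1\cdots\psi_m$. By the theorems of Khintchine, Groshev \cite{Gr} and Schmidt \cite{Sch}, the number of solutions for Lebesgue almost every $\theta$ is finite or infinite according as $\sum_k\psi(k)$ converges or diverges, and in the second case it obeys an asymptotic formula. We ask whether this remains true when $\theta$ is confined to a fractal, for instance when all its entries lie in the middle-thirds Cantor set.

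For vectors the question goes back to Mahler \cite{Ma} and to Kleinbock, Lindenstrauss and Weiss \cite[Question 10.1]{KLW}. Khalil and Luethi \cite{KL} answered it for rational self-similar measures of large dimension, and B\'enard, He and Zhang \cite{BHZ1,BHZ2} for all irreducible self-similar measures; Shao \cite{Shao} treated their smooth images. After qualitative work of Khalil, Luethi and Weiss \cite{KLuW}, Aggarwal and Gorodnik \cite{AG} proved a weighted theorem for products of self-similar measures with one contraction ratio. Zhang \cite{Z} removed the condition on the ratios and obtained equidistribution on the whole expanding cone. All these papers have $n=1$. Their equidistribution theorems pass to $m=1$ by duality, but not beyond.

For $m,n\ge2$ much less is known. Kleinbock, Margulis and Wang \cite{KMW} proved extremality results, which concern $\psi(k)=k^{-1-\eps}$. Simmons and Weiss \cite{SW} introduced a natural class of self-similar measures on $\M$. They proved that typical diagonal trajectories equidistribute, which settles $\psi(k)=\eps/k$. Prohaska, Sert and Shi \cite{PSS} extended this to weights adapted to the iterated function system. The last two works use measure classification and give no rate, so they do not reach a general $\psi$. The effective theorem of B\'enard and He \cite{BH2} concerns Zariski dense random walks, while the walks arising here lie in a parabolic subgroup. We know of no earlier Khintchine dichotomy for a singular self-similar measure on $\M$ with $m,n\ge2$.

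In this paper we prove the dichotomy and the counting formula for all $m$ and $n$ (Theorem \ref{thm:count}). They follow from an exponential equidistribution theorem (Theorem \ref{thm:equi}), which is the fractal counterpart of a theorem of Kleinbock and Margulis \cite{KM12}.

The idea we take from \cite{AG} is the \emph{cone upgrade}. One writes a diagonal element as $a_\ell g$, where $a_\ell$ has equal weights. One then cuts the measure into pieces that $g$ expands to unit size. On each piece $g$ only moves the base point, and non-divergence controls where it moves it. For Lebesgue measure this factorisation appears in \cite{KM12}, and it is also used in \cite{Z}. It reduces all weights, as well as the correlations between two times, to one statement about $a_\ell$ at arbitrary base points.

For vectors that statement is supplied by \cite{BHZ2}. For matrices it has to be proved, and our proof depends on the reduction to equal weights. The filtration of the Lie algebra defined by $a_\ell$ is preserved by the opposite parabolic subgroup. Its unipotent translates are therefore as generic as its translates by the whole group, which fails for unequal weights. We follow the scheme of \cite{BFLM,BH1,BHZ1,BHZ2}: create a little dimension, increase it by a projection theorem, and finish by mixing. The projection theorem of Bourgain and He \cite{Bo,He} needs a transversality hypothesis, which is known to fail already for vectors \cite{BHZ2}. We show that if dimension does not increase, then no projection along an iterated sum or intersection of the relevant subspaces gains dimension either. Von Staudt's constructions of addition and multiplication then produce such a subspace which is transverse, and this gives a contradiction.

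\medskip

Section \ref{sec:prelim} sets up the decomposition of the measures and lists the standard facts we use. Section \ref{sec:nondiv} proves non-divergence and Section \ref{sec:proj} the projection estimate. Section \ref{sec:equal} treats the equal-weight flow, and Section \ref{sec:cone} deduces Theorem \ref{thm:equi}. The two parts of Theorem \ref{thm:count} are proved in Sections \ref{sec:conv} and \ref{sec:div}.

We put $d=m+n$ and assume $d\ge3$; for $d=2$ see \cite{BHZ1,BHZ2}.

\begin{defn}
A probability measure $\nu$ is \emph{generated} by finitely many contractions $\phi_e$ if $\nu=\sum_ep_e(\phi_e)_*\nu$ for some $p_e>0$ with sum $1$. We consider two types of measures on $\M$.
\begin{enumerate}
\item[(P)] $\nu=\bigotimes_{i,j}\nu_{ij}$, where each $\nu_{ij}$ is generated by maps $x\mapsto c_ex+b_e$ of $\R$ with $0<|c_e|<1$ and no common fixed point. The maps may depend on $(i,j)$.
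\item[(S)] $\nu$ is generated by maps $\theta\mapsto c_eO_e\theta O_e'+B_e$ with $0<c_e<1$, $O_e\in\mathrm O(m)$, $O'_e\in\mathrm O(n)$ and $B_e\in\M$, and $\supp\nu$ lies in no affine hyperplane.
\end{enumerate}
\end{defn}

The maps in (S) are the algebraic similarities of \cite{SW}. No separation, rationality or dimension hypothesis is made.

\begin{defn}[\cite{AG}]
The tuple $\Psi$ is \emph{balanced} if there is $\lambda>0$ with $\psi_i\le\psi^\lambda$ for all $i$.
\end{defn}

This includes the usual weighted setting $\psi_i=\psi^{r_i}$, where the $r_i$ are positive with sum $1$ and $\psi$ is any non-increasing function. Our arithmetic result is as follows.

\begin{thm}\label{thm:count}
Suppose that either $\nu$ is of type {\rm(P)} and $\Psi$ is balanced, or $\nu$ is of type {\rm(S)}, $\psi_1=\dots=\psi_m$ and $w_1=\dots=w_n$. Let $\cN_T(\theta)$ be the number of solutions of \eqref{eq:system} with $\|q\|_\bw<T$, and put $V(T)=2^d\int_1^T\psi$.
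\begin{enumerate}
\item If $\sum_k\psi(k)<\infty$, then \eqref{eq:system} has finitely many solutions for $\nu$-almost every $\theta$.
\item If $\sum_k\psi(k)=\infty$, then there is $c>0$ such that, for $\nu$-almost every $\theta$,
\[
\cN_T(\theta)=V(T)+O_\theta\bigl(V(T)^{1-c}\bigr)\qquad(T\to\infty).
\]
\end{enumerate}
\end{thm}

\begin{exm}
Choose the entries of $\theta$ independently from the middle-thirds Cantor set, and let $\varphi:[1,\infty)\to(0,1)$ be non-increasing. Almost surely, $\|\theta q+p\|_\infty\le\varphi(\|q\|_\infty)$ has infinitely many solutions if and only if $\sum_kk^{n-1}\varphi(k)^m=\infty$. The same holds if different entries are taken from Cantor sets in different bases.
\end{exm}

Let $G=\SL_d(\R)$, and let $\X=G/\SL_d(\Z)$ be the space of unimodular lattices, with its invariant probability measure $\mu$. For $x\in\X$ put $\hgt(x)=\max\{1,\max_{v\in x\setminus\{0\}}|v|^{-1}\}$. For $\bt\in[0,\infty)^d$ with $t_1+\dots+t_m=t_{m+1}+\dots+t_d$, put $\lfloor\bt\rfloor=\min_it_i$ and
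\[
g_\bt=\diag(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_d}),\qquad
u(\theta)=\begin{pmatrix}I_m&\theta\\0&I_n\end{pmatrix}.
\]
The $g_\bt$ form the closed expanding cone $A^+$. It contains the equal-weight ray
\[
a_t=\diag(e^{nt/d}I_m,e^{-mt/d}I_n),\qquad t\ge0,
\]
for which $a_tu(\theta)a_t^{-1}=u(e^t\theta)$. Set $A_\nu=A^+$ in case (P), and $A_\nu=\{a_t:t\ge0\}$ in case (S). Our dynamical result is as follows.

\begin{thm}\label{thm:equi}
Let $\nu$ be of type {\rm(P)} or {\rm(S)}. There are $\delta_*>0$ and $l\in\N$ such that, for all $g_\bt\in A_\nu$, $x\in\X$ and $f\in C_c^\infty(\X)$,
\begin{equation}\label{eq:single}
\int f(g_\bt u(\theta)x)\,d\nu(\theta)=\mu(f)+O\bigl(\hgt(x)e^{-\delta_*\lfloor\bt\rfloor}\|f\|_{C^l}\bigr).
\end{equation}
If also $g_{\bt'}\in A_\nu$, $x'\in\X$ and $f'\in C_c^\infty(\X)$, then
\begin{multline}\label{eq:double}
\int f(g_\bt u(\theta)x)f'(g_{\bt'}u(\theta)x')\,d\nu(\theta)
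=\mu(f)\int f'(g_{\bt'}u(\theta)x')\,d\nu(\theta)\\
+O\bigl(\hgt(x)e^{-\delta_*\min\{\lfloor\bt\rfloor,\Delta\}}\|f\|_{C^l}\|f'\|_{C^1}\bigr),
\end{multline}
where $\Delta=\min_{i\le m<j}(t_i+t_j-t'_i-t'_j)$. The implied constants depend only on $\nu$.
\end{thm}

\begin{rem}
For type (P) and $n=1$, estimate \eqref{eq:single} is due to Zhang \cite{Z}. For type (S) we make no claim about unequal weights, since the cone upgrade cuts different entries at different scales. The exponent $\delta_*$ comes partly from an argument by contradiction, and we do not compute it.
\end{rem}

\section{Notation and preliminaries}\label{sec:prelim}

We fix $\nu$ of type (P) or (S). Implied constants may depend on $\nu$, and test functions are real-valued. Put $U=u(\M)$, $\g=\mathfrak{sl}_d(\R)$ and $D=\dim\g$. Matrices of determinant $-1$ also act on $\X$ and preserve $\mu$. In particular so does the block diagonal group $K=\mathrm O(m)\times\mathrm O(n)$, which commutes with $a_t$. For block diagonal $g$, define $g\cdot\theta$ by $u(g\cdot\theta)=gu(\theta)g^{-1}$.

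\subsection{Decomposition of the measures}

Let $c_*$ be the least of the numbers $|c_e|$. In case (S), let $\cF$ consist of the images of $\nu$ under $\theta\mapsto r\theta$ with $c_*<r\le1$. In case (P), let it consist of the images under $(\theta_{ij})\mapsto(r_{ij}\theta_{ij})$ with $c_*<|r_{ij}|\le1$. All estimates below are uniform over $\cF$.

Let $(\Sigma,\PP)$ be the coding space of $\nu$ with its Bernoulli measure. A point $\omega\in\Sigma$ is one infinite word in case (S), and a family of $mn$ infinite words in case (P). For $\sigma\in\cF$, the coding map followed by the scaling gives $\theta^\sigma:\Sigma\to\M$ with law $\sigma$. We regard the scaling factors as part of the datum $\sigma$.

\begin{lem}\label{lem:decomp}
Let $\sigma\in\cF$ and $g\in A_\nu$. There are a finite partition $\cP_g$ of $\Sigma$ and $\cP_g$-measurable $B_g\in\M$, $k_g\in K$, $\sigma_g\in\cF$ such that
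\begin{equation}\label{eq:decomp}
\theta^\sigma(\omega)=B_g+g^{-1}k_g\cdot\theta',\qquad\theta'=\theta^{\sigma_g}(\omega'),
\end{equation}
where $\omega'$ has law $\PP$ and is independent of $\cP_g$. For $g=a_t$ we use the subscript $t$. Then $\sigma_t$ takes at most $(2+t)^{O(1)}$ values. Moreover, $\cP_{t+\ell}$ is obtained by refining $\cP_t$ with the partition $\cP_\ell$ of $\sigma_t$, applied to $\omega'$.
\end{lem}

\begin{proof}
In case (S), cut the word after its shortest prefix $e_1\cdots e_k$, possibly empty, with $rc_{e_1}\cdots c_{e_k}\le e^{-t}$. In case (P), cut the $(i,j)$-th word in the same way, using absolute values and the threshold $e^{-t_i-t_{m+j}}$. The prefixes define $\cP_g$ and the tails form $\omega'$. Each product of ratios, divided by its threshold, has modulus in $(c_*,1]$. These quotients define $\sigma_g$. The orthogonal parts define $k_g$, which is trivial in case (P). This gives \eqref{eq:decomp}.

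For $g=a_t$ the prefixes have length $O(1+t)$, and $\sigma_t$ depends only on how often each letter occurs. The last assertion follows from the cutting rule.
\end{proof}

The matrices $B_g$ and $\theta'$ are uniformly bounded. Given $x\in\X$, put $y_g=k_g^{-1}gu(B_g)x$. With $\theta=\theta^\sigma(\omega)$, identity \eqref{eq:decomp} becomes
\begin{equation}\label{eq:absorb}
gu(\theta)x=k_gu(\theta')y_g.
\end{equation}
Let $k',B'$ be the data of $(\sigma_t,\omega')$ at time $\ell$. Then $|\theta'-B'|\ll e^{-\ell}$ and
\begin{equation}\label{eq:markov}
y_{t+\ell}=a_\ell k'^{-1}u(B')y_t=h\,a_\ell u(\theta')y_t.
\end{equation}
The second equality is \eqref{eq:absorb} for $\sigma_t$. The element $h$ lies in a fixed compact set and depends only on $\ell$, $\sigma_t$ and $\omega'$.

We need non-concentration near hypersurfaces; compare \cite[\S4]{BHZ2}. For a polynomial $Q$, let $\|Q\|$ be the largest modulus of a coefficient.

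\begin{lem}\label{lem:poly}
For $j,N\in\N$ there are $C,\kappa>0$ such that
\[
\sigma^{\otimes j}\{|Q|\le\eps\|Q\|\}\le C\eps^\kappa
\]
for all $\sigma\in\cF$, $\eps>0$ and nonzero polynomials $Q$ on $\M^j$ of degree at most $N$.
\end{lem}

\begin{proof}
The set $S=\supp\nu$ is Zariski dense. In case (P) it is a product of infinite sets. In case (S), suppose that $Q\neq0$ vanishes on $S$ and has least possible degree. Its gradient is then nonzero at some point of $S$. This point lies in similar copies of $S$ inside $S$ with ratios $c\to0$, and these copies are within $O(c^2)$ of the tangent hyperplane. So $S$ is within $O(c)$ of a hyperplane for arbitrarily small $c$, a contradiction.

By compactness, $\max|Q|\gg\|Q\|$ on $(\supp\sigma)^j$. Use the product partitions of $\Sigma^j$, still denoted $\cP_t$. For a large fixed $t_0$ there is then an atom of $\cP_{t_0}$ on which $|Q|\gg\|Q\|$. Its probability is at least some fixed $p>0$.

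On an atom of $\cP_{it_0}$, identity \eqref{eq:decomp} turns $Q$ into a polynomial in $\theta'$ of norm $\gg e^{-Nit_0}\|Q\|$. So every such atom contains an atom of $\cP_{(i+1)t_0}$, of relative measure at least $p$, on which $|Q|\ge c'e^{-Nit_0}\|Q\|$. Hence $|Q|<c'e^{-NJt_0}\|Q\|$ has probability at most $(1-p)^J$ for each $J$.
\end{proof}

In particular there is $\kappa_0>0$ such that each $\sigma\in\cF$ gives mass $O(r^{\kappa_0})$ to balls of radius $r$.

\subsection{Metric, norms and mixing}

The Hilbert--Schmidt norm on $\g$ defines a right-invariant metric on $G$ and a metric on $\X$. Left translation by $g$ is $\|\Ad g\|$-Lipschitz. By \cite[Prop.~3.5]{KM12} there is $c_0>0$ such that
\begin{equation}\label{eq:inj}
g\mapsto gy\ \text{ is an isometry on the ball of radius }c_0\hgt(y)^{-d}\text{ about the identity.}
\end{equation}
The norm $\|f\|_{C^l}$ is the sum of the suprema of the derivatives of $f$ of order at most $l$ along a basis of $\g$. Thus $\|f\circ g\|_{C^l}\ll\|\Ad g\|^l\|f\|_{C^l}$. Exponential mixing (see \cite[\S2.4]{KM96}) gives $\delta_0>0$ and $l\ge1$ such that, for $f_1,f_2\in C_c^\infty(\X)$ and $g\in G$,
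\begin{equation}\label{eq:mix}
\mu\bigl((f_1\circ g)f_2\bigr)=\mu(f_1)\mu(f_2)+O\bigl(\|g\|^{-\delta_0}\|f_1\|_{C^l}\|f_2\|_{C^l}\bigr).
\end{equation}

\subsection{Siegel transforms}

For a bounded, compactly supported Borel function $f\ge0$ on $\R^d$, put $\widehat f(x)=\sum_{v\in x\setminus\{0\}}f(v)$. Since $d\ge3$, the formulae of Siegel and Rogers \cite{Ro} give
\begin{equation}\label{eq:rogers}
\mu(\widehat f)=\int f,\qquad
\Cov_\mu(\widehat f_1,\widehat f_2)=\sum_{\substack{a\in\N,\ b\in\Z\setminus\{0\}\\\gcd(a,b)=1}}\int f_1(az)f_2(bz)\,dz.
\end{equation}
These covariances are non-negative, and $\widehat f$ has variance $O(\int f)$ when $f\le1$. Also $\widehat f\in L^p(\mu)$ for $p<d$ \cite[Lemmas 3.1 and 3.10]{EMM}.

\section{Non-divergence estimates}\label{sec:nondiv}

This section controls the base points $y_g$ on the whole closed cone. For vectors, estimates of this kind are proved with height functions in \cite{AG,Z}.

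\begin{prop}\label{prop:nondiv}
There is $\kappa_1\in(0,1]$ such that, for all $\sigma\in\cF$, $g\in A^+$ and $x\in\X$,
\[
\int\hgt(gu(\theta)x)^{\kappa_1}\,d\sigma(\theta)\ll\hgt(x)^{\kappa_1}.
\]
Consequently $\EE\hgt(y_g)^{\kappa_1}\ll\hgt(x)^{\kappa_1}$ for $g\in A_\nu$.
\end{prop}

The measure $\sigma$ need not be doubling, but $\PP$ is, so we work on the coding space. A function $F$ is \emph{$(C,\kappa)$-good} if $\PP(B\cap\{|F|<\eps\sup_B|F|\})\le C\eps^\kappa\PP(B)$ for all balls $B$ and all $\eps>0$. We use the following case of \cite[Thm.~2.2]{K}.

\begin{thm}\label{thm:K}
Let $\Sigma$ be a compact ultrametric space with a fully supported probability measure satisfying $\PP(B(\omega,3r))\le C\,\PP(B(\omega,r))$. Let $h:\Sigma\to G$ be continuous and $0<\rho\le1$. Suppose that for every nonzero subgroup $\Lambda\le\Z^d$ the covolume of $h(\omega)\Lambda$ is $(C,\kappa)$-good and has supremum at least $\rho^{\operatorname{rank}\Lambda}$. Then, for $0<\eps\le\rho$, the lattice $h(\omega)\Z^d$ has a nonzero vector shorter than $\eps$ with probability $O_{C,d}((\eps/\rho)^\kappa)$.
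\end{thm}

The next lemma is a version of a standard expansion property; compare \cite[\S3]{KM12}.

\begin{lem}\label{lem:expand}
For $\sigma\in\cF$, $g\in A^+$ and $v\in\bigwedge^j\R^d$ we have $\max_{\theta\in\supp\sigma}|gu(\theta)v|\gg|v|$.
\end{lem}

\begin{proof}
The $U$-fixed subspace is spanned by the basis vectors $e_I$ with $I\subset\{1,\dots,m\}$ or $I\supset\{1,\dots,m\}$. No element of $A^+$ contracts these vectors. So $|gu(\theta)v|\ge|\pi u(\theta)v|$, where $\pi$ is the orthogonal projection onto that subspace.

If $v\ne0$, the span of $Uv$ contains a nonzero fixed vector, since $U$ is unipotent. The polynomial $|\pi u(\theta)v|^2$ is therefore nonzero. By compactness its norm is $\gg|v|^2$, and Lemma \ref{lem:poly} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondiv}]
Give two points of $\Sigma$ distance $e^{-k}$, where $k$ is the largest integer for which they share an atom of $\cP_k$. Balls are atoms. The doubling condition holds because passing from $\cP_k$ to $\cP_{k+2}$ adds boundedly many letters.

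Write $x=g_0\Z^d$ and $h(\omega)=gu(\theta^\sigma(\omega))g_0$. On any atom, the squared covolume of $h(\omega)\Lambda$ is a polynomial in $\theta'$ of degree at most $2d$. By Lemma \ref{lem:poly} the covolume is $(C,\kappa)$-good, with uniform constants. By Lemma \ref{lem:expand} and Minkowski's theorem we may take $\rho\asymp\hgt(x)^{-1}$. Theorem \ref{thm:K} gives
\[
\sigma\{\theta:\hgt(gu(\theta)x)>R\}\ll(\hgt(x)/R)^\kappa.
\]
Integrating proves the first claim for $\kappa_1=\min\{1,\kappa/2\}$. The second follows from \eqref{eq:absorb}.
\end{proof}

\section{Projection estimates}\label{sec:proj}

This section proves the linear statement behind the growth of dimension. It is a multislicing estimate in the sense of \cite{BH1}. Throughout, $\delta=e^{-\ell}$ and
\[
\mathcal B_\theta=\{v\in\g:|\Ad(a_\ell u(\theta))v|\le\delta\}.
\]

\begin{prop}\label{prop:linear}
For $0<\alpha<D$ there is $\eps>0$ such that the following holds for all large $\ell$. Let $\sigma\in\cF$, and let $\eta$ be a finitely supported measure on $\g$ with $\eta(B(v,r))\le r^\alpha$ for all $v$ and all $r\in[\delta^2,1]$. Then
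\[
(\eta\otimes\sigma)\{(v,\theta):\eta(v+\mathcal B_\theta)>\delta^{\alpha+\eps}\}\le\delta^\eps\eta(\g).
\]
\end{prop}

We use He's extension \cite[Thm.~1]{He} of Bourgain's projection theorem \cite{Bo}. Let $N_\delta$ denote the $\delta$-covering number. For subspaces $E,Y$ of complementary dimensions, let $\angle(E,Y)$ be the modulus of the determinant formed by orthonormal bases of $E$ and $Y$.

\begin{thm}\label{thm:He}
Let $0<k<D$ be an integer, $0<\alpha<D$ and $\kappa>0$. There is $\eps_0>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit ball of $\R^D$, and let $E$ be a random $k$-plane. Suppose that $N_\delta(A)\ge\delta^{-\alpha+\eps_0}$ and
\[
N_\delta(A\cap B(v,r))\le\delta^{-\eps_0}r^\kappa N_\delta(A),\qquad
\PP(\angle(E,Y)\le r)\le\delta^{-\eps_0}r^\kappa
\]
for all $r\ge\delta$, all $v$ and all $(D-k)$-planes $Y$. Then, with probability at least $1-\delta^{\eps_0}$, the orthogonal projection $\pi_E$ satisfies $N_\delta(\pi_EA')\ge\delta^{-\alpha k/D-\eps_0}$ for every $A'\subset A$ with $N_\delta(A')\ge\delta^{\eps_0}N_\delta(A)$.
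\end{thm}

Write $\g=\g^+\oplus\g^0\oplus\g^-$, where $\Ad(a_\ell)$ acts by $e^\ell$, $1$ and $e^{-\ell}$. Put $\beta=mn/D$, so that $\dim\g^\pm=\beta D$ and $\beta<1/2$. Let $\Pi_1(\theta)v$ be the component of $\Ad(u(\theta))v$ in $\g^+\oplus\g^0$, and let $\Pi_2(\theta)v$ be its component in $\g^+$. The kernels are
\[
W_1(\theta)=\Ad(u(-\theta))\g^-,\qquad W_2(\theta)=\Ad(u(-\theta))(\g^0\oplus\g^-).
\]

\subsection{Sums and intersections of generic kernels}

Let $W$ be $W_1$ or $W_2$. Let $\KK$ be the field of real rational functions in the entries of matrices $\theta_1,\theta_2,\dots$. Let $\cL$ be the smallest family of subspaces of $\g_\KK=\g\otimes\KK$ that contains $0$, $\g_\KK$ and all $W(\theta_i)$, and is closed under sums and intersections. It is countable.

A \emph{copy} of $E\in\cL$ is obtained by replacing its variables $\theta_i$ with new ones. The \emph{values} of a subspace or a matrix over $\KK$ are its specialisations at real points outside a proper subvariety. Their linear span does not change if that subvariety is enlarged.

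\begin{lem}\label{lem:irred}
\begin{enumerate}
\item If $E,F\in\cL$ involve disjoint sets of variables, $E\ne0$ and $F\ne\g_\KK$, then $E\not\subset F$.
\item Let $\g_\KK=E\oplus F$ with $E,F\in\cL$ nonzero, and let $P$ be the projection onto $E$ along $F$. Then the identity and the values of $P$ generate the algebra $\End(\g)$.
\end{enumerate}
\end{lem}

\begin{proof}
An element of $\cL$ is given by a formula in sums and intersections. We may evaluate the formula at any tuple $(\Ad(g_i)W(0))_{i\le j}$. On a Zariski open subset of $G^j$ this gives a regular map to a Grassmannian, equivariant for the diagonal action of $G$. The lower block triangular group $P^-$ preserves $W(0)$, and $UP^-$ is Zariski open in $G$. Restricting the $g_i$ to $U$ therefore does not change the span of the values. So the span of the values of $E$ is $G$-invariant. Likewise, the span of the values of $P$ is invariant under conjugation by $G$.

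In (1), the values of $E$ span $\g$ by irreducibility. Fixing generic values for the variables of $F$ proves the claim.

In (2), let $\mathcal C$ be the complexification of the algebra in question. It is normalised by $G$. Its radical maps $\g_\CC$ into a proper invariant subspace, and so vanishes. The connected group $G$ fixes its central idempotents, so $\mathcal C$ is simple by irreducibility. Hence $\g_\CC=V_1\otimes V_2$ with $\mathcal C=\End(V_1)\otimes1$. As $P$ is not scalar, $\dim V_1>1$.

Derivations of $\mathcal C$ are inner. Therefore $\operatorname{ad}Y=\rho_1(Y)\otimes1+1\otimes\rho_2(Y)$ for traceless representations $\rho_1,\rho_2$ of $\g_\CC$. Suppose that $\dim V_2>1$. By irreducibility both representations are nontrivial, hence faithful. For bases $(Y_i)$, $(Y^i)$ dual under the Killing form, the operator $\sum_i\rho_1(Y_i)\otimes\rho_2(Y^i)$ is then nonzero, traceless and commutes with $\g_\CC$. This contradicts Schur's lemma.
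\end{proof}

\begin{lem}\label{lem:transverse}
For $W=W_1$ there is $E\in\cL$ with $0<\dim E<D$ such that $E\cap(Y\otimes\KK)=0$ for every real subspace $Y\subset\g$ of dimension $D-\dim E$.
\end{lem}

\begin{proof}
\noindent\textbf{Step 1: Coordinates.}
Let $F\in\cL$ be nonzero of least dimension $k$, and take successive copies $F_0,F_1,\dots$ of it. By minimality, a copy either meets a sum of other copies trivially or is contained in it. By Lemma \ref{lem:irred}(1), the latter happens only if the sum is $\g_\KK$. Thus $D=rk$ for an integer $r$, and any $r$ copies are in direct sum. Since $k\le mn<D/2$, we have $r\ge3$.

Identify $\g_\KK$ with $(\KK^k)^r$ so that $F_1,\dots,F_r$ are the factors and $F_0$ is the diagonal. This identification can be chosen to involve only the variables of $F_0,\dots,F_r$. We call them the frame variables.

\smallskip\noindent\textbf{Step 2: A ring.}
We use von Staudt's construction, in the form familiar from \cite{vN}. For $i\ne j$ and $T\in\mathrm M_k(\KK)$, let $\Gamma_{ij}(T)\subset F_i+F_j$ be the graph $x_j=Tx_i$. We have
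\[
\Gamma_{ij}(I)=\Bigl(F_0+\sum_{h\ne0,i,j}F_h\Bigr)\cap(F_i+F_j)\in\cL,
\]
where $h\le r$. For distinct $i,j,h\in\{1,\dots,r\}$,
\[
\bigl(\Gamma_{ij}(T)+\Gamma_{jh}(S)\bigr)\cap(F_i+F_h)=\Gamma_{ih}(-ST).
\]
Taking $S=T=I$ shows that all $\Gamma_{ij}(-I)$ lie in $\cL$. Taking $S=-I$ or $T=-I$ then shows that $\cR=\{T:\Gamma_{ij}(T)\in\cL\}$ does not depend on $(i,j)$. It is closed under negation and products. It is closed under sums because
\[
\Bigl[\bigl((\Gamma_{12}(T)+F_3)\cap(\Gamma_{13}(S)+F_2)\bigr)+\Gamma_{32}(-I)\Bigr]\cap(F_1+F_2)=\Gamma_{12}(T+S).
\]

The graph $\Gamma=\{(x,T_2x,\dots,T_rx)\}$ lies in $\cL$ if and only if all $T_j\in\cR$. Indeed, let $H_j$ be the sum of the factors other than $F_1$ and $F_j$. Then $\Gamma=\bigcap_j(\Gamma_{1j}(T_j)+H_j)$ and $\Gamma_{1j}(T_j)=(\Gamma+H_j)\cap(F_1+F_j)$.

\smallskip\noindent\textbf{Step 3: The ring is large.}
Take $r$ further copies $F_1',\dots,F_r'$ of $F$. Each is a graph as above. Together they give the block columns of a matrix $C\in\mathrm M_r(\cR)$, invertible over $\KK$. The projection onto $F_1'$ along the sum of the others is $P=C\diag(I,0,\dots,0)C^{-1}$.

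Fix generic real values of the frame variables. Let $\mathcal A\subset\mathrm M_k(\R)$ be the unital real algebra generated by the values of the blocks of $C$. The algebra $\mathrm M_r(\mathcal A)$ contains the values of $C$, hence their inverses, hence the values of $P$. Lemma \ref{lem:irred}(2) gives $\mathcal A=\mathrm M_k(\R)$.

Let $\cR_0\subset\cR$ be the ring generated by the blocks of $C$ and their copies. Here and below, copies keep the frame variables. Let $J\subset\mathrm M_k(\R)$ be the span of the values of all first derivatives of elements of $\cR_0$ in the other variables. It is nonzero, since $P$ is not constant. Multiplying by a block of $C$ in new variables shows that $J$ is a two-sided ideal of $\mathcal A$. So $J=\mathrm M_k(\R)$.

A suitable sum $T$ of $k^2$ elements of $\cR_0$ in disjoint variables is therefore a submersion at some point. Let $E$ be the graph defined by $r-1$ copies of $T$. Its specialisations cover an open subset of the Grassmannian of $k$-planes. Every such open set contains a complement of any given $Y$, and the lemma follows.
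\end{proof}

\subsection{Entropy of projections}

Let $[v]_\rho$ denote the cube containing $v$ in the grid of mesh $\rho$, and let $H$ denote Shannon entropy. We consider sequences of random variables $(\xi,\theta_1,\theta_2,\dots)$, indexed by $\ell\to\infty$. Call such a sequence \emph{admissible} if $\xi$ takes finitely many values in the unit ball of $\g$ and, given $\xi$, the $\theta_i$ are independent with a common law bounded by $e^{o(\ell)}\sigma$. Here $\sigma\in\cF$ and the term $o(\ell)$ depend only on $\ell$.

The next lemma is an entropy form of the subcritical estimates of B\'enard--He \cite{BH2} and Lin \cite{Lin}, which also rest on submodularity and irreducibility. We give a proof because we need its case of equality.

\begin{lem}\label{lem:sub}
Take an admissible sequence, $\rho\in\{\delta,\delta^2\}$, a function $Z$ of $\xi$, and $\Pi\in\{\Pi_1,\Pi_2\}$. Then
\[
H\bigl([\Pi(\theta_1)\xi]_\rho\mid Z,\theta_1\bigr)\ge\frac{\operatorname{rank}\Pi}{D}H\bigl([\xi]_\rho\mid Z\bigr)-o(\ell).
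\]
\end{lem}

\begin{proof}
For fixed $j$, the conditional law of $\Theta=(\theta_1,\dots,\theta_j)$ given $\xi$ is at most $e^{o(\ell)}\sigma^{\otimes j}$. So the mutual information satisfies
\begin{equation}\label{eq:info}
I(\xi;\Theta\mid Z)\le I(\xi;\Theta)=o(\ell).
\end{equation}
For a fixed polynomial $Q\ne0$, Lemma \ref{lem:poly} gives $\PP(|Q(\Theta)|\le e^{-u})\le e^{o(\ell)-\kappa u}$. Hence every fixed matrix $S$ over $\KK$ is defined almost surely, and
\begin{equation}\label{eq:log}
\EE\log(2+\|S(\Theta)\|)=o(\ell).
\end{equation}

Let $\cL$ be built from $W=\ker\Pi$. For $E\in\cL$ choose a matrix $T$ over $\KK$ with kernel $E$. Put
\[
h(E)=H\bigl([T(\Theta)\xi]_\rho\mid Z,\Theta\bigr),
\]
where $\Theta$ includes the variables of $T$. By \eqref{eq:info}, enlarging $\Theta$ changes $h(E)$ by $o(\ell)$. If $\ker T\subset\ker T'$, then $T'=ST$ for some $S$. By \eqref{eq:log}, the entropy of $[T'\xi]_\rho$ given $[T\xi]_\rho$ and $\Theta$ is then $o(\ell)$. In particular the choice of $T$ affects $h(E)$ only by $o(\ell)$.

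Let $Y_1,Y_2,Y_3$ be the variables $[T\xi]_\rho$ attached to $E$, $E'$ and $E+E'$. The pair $(Y_1,Y_2)$ is attached to $E\cap E'$. The inequality $H(Y_1,Y_2)+H(Y_3)\le H(Y_1,Y_3)+H(Y_2,Y_3)$, applied conditionally, gives
\[
h(E\cap E')+h(E+E')\le h(E)+h(E')+o(\ell).
\]

We have $0\le h(E)\le h(0)+o(\ell)$ and $h(0)=O(\ell)$. So any subsequence has a further subsequence along which
\[
\varphi(E)=\lim\frac1\ell\Bigl(h(E)-\frac{\operatorname{codim}E}{D}h(0)\Bigr)
\]
exists for every $E\in\cL$. The function $\varphi$ is bounded, vanishes at $0$ and $\g_\KK$, and takes equal values on copies. It satisfies
\begin{equation}\label{eq:submod}
\varphi(E\cap E')+\varphi(E+E')\le\varphi(E)+\varphi(E').
\end{equation}
It suffices to prove that $\varphi\ge0$.

Suppose that $\varphi_0=\inf\varphi<0$. Let $k$ be the largest dimension such that the infimum over subspaces of dimension $k$ is $\varphi_0$. Then $0<k<D$. Take $E$ of dimension $k$ with $\varphi(E)\le\varphi_0+\eps$, and a copy $E'$. By \eqref{eq:submod}, $\varphi(E+E')\le\varphi_0+2\eps$. By Lemma \ref{lem:irred}(1), $\dim(E+E')>k$. For small $\eps$ this contradicts the choice of $k$.
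\end{proof}

\begin{lem}\label{lem:super}
Let $0<\alpha<D$. No admissible sequence satisfies $\PP(\xi\in B(v,r))\le e^{o(\ell)}r^\alpha$, uniformly in $v$ and $r\ge\delta$, together with
\[
H([\xi]_\delta)=\alpha\ell+o(\ell),\qquad
H\bigl([\Pi_1(\theta_1)\xi]_\delta\mid\theta_1\bigr)=(1-\beta)\alpha\ell+o(\ell).
\]
\end{lem}

\begin{proof}
Suppose that one does. Form $\varphi$ as above, with $\Pi=\Pi_1$, $\rho=\delta$ and $Z$ constant. Then $\varphi(W_1(\theta_i))=0$. Since $\varphi\ge0$, inequality \eqref{eq:submod} shows that $\varphi$ vanishes on all of $\cL$.

Let $E$ be given by Lemma \ref{lem:transverse}, and let $k=\operatorname{codim}E$. The orthogonal projection $\pi$ onto $E^\perp$ is a matrix over $\KK$ with kernel $E$. Thus
\begin{equation}\label{eq:critical}
H\bigl([\pi(\Theta)\xi]_\delta\mid\Theta\bigr)=\alpha k\ell/D+o(\ell).
\end{equation}
We contradict this by means of Theorem \ref{thm:He}.

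Every $\delta$-cube has probability at most $\delta^{\alpha-o(1)}$, and the entropy is $\alpha\ell+o(\ell)$. By Markov's inequality, for a suitable $o(1)$ the cubes of probability at least $\delta^{\alpha+o(1)}$ carry mass $1-o(1)$. Let $A$ be the set of values of $\xi$ in these cubes. Then $N_\delta(A)=\delta^{-\alpha+o(1)}$, and $N_\delta(A\cap B(v,r))\le e^{o(\ell)}r^\alpha N_\delta(A)$ for $r\ge\delta$.

Choose a Pl\"ucker vector $e(\Theta)$ for $E$ with polynomial entries. Given a $(D-k)$-plane $Y$, let $y$ be a unit Pl\"ucker vector for $Y^\perp$. Since $\Theta$ is bounded,
\[
\angle(E^\perp,Y)=\angle(E,Y^\perp)\gg|e(\Theta)\wedge y|.
\]
The polynomial $e\wedge y$ is nonzero by Lemma \ref{lem:transverse}. By compactness its norm is bounded below uniformly in $Y$. Lemma \ref{lem:poly} gives $\PP(\angle(E^\perp,Y)\le r)\le e^{o(\ell)}r^\kappa$ for a fixed $\kappa\in(0,\alpha]$. So Theorem \ref{thm:He} applies to $A$ and $E^\perp$.

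Put $N=\delta^{-\alpha k/D-\eps_0/2}$. Let $A_\Theta$ be the set of $v\in A$ such that, given $\Theta$, the cube $[\pi(\Theta)v]_\delta$ contains $\pi(\Theta)\xi$ with probability at least $1/N$. Then $N_\delta(\pi(\Theta)A_\Theta)\ll N$. For those $\Theta$ at which the conclusion of Theorem \ref{thm:He} holds, this forces $N_\delta(A_\Theta)<\delta^{\eps_0}N_\delta(A)$. The unconditional law of $\xi$ then gives $A_\Theta$ mass at most $\delta^{\eps_0-o(1)}$.

The law of $(\xi,\Theta)$ is at most $e^{o(\ell)}$ times the product of the law of $\xi$ with $\sigma^{\otimes j}$. Hence $\xi\in A\setminus A_\Theta$ with probability $1-o(1)$. The entropy in \eqref{eq:critical} is therefore at least $(1-o(1))\log N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Suppose that the conclusion fails along a sequence with $\ell\to\infty$ and $\eps\to0$. Let $\mathcal E$ be the set of pairs in the statement, and $\mathcal E_v$ its section at $v$.

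Tile $\g$ by cubes $Q$ of diameter $1$. The sets $\mathcal B_\theta$, $\theta\in\supp\sigma$, are uniformly bounded. Let $Q^*$ be a neighbourhood of $Q$ of fixed radius containing all the sets $Q+\mathcal B_\theta$. The $Q^*$ have bounded overlap. So for some $Q$ and a fixed $c>0$,
\[
(\eta\otimes\sigma)(\mathcal E\cap(Q\times\M))>2c\delta^\eps\Lambda,\qquad\text{where }\Lambda=\eta(Q^*)\ll1.
\]
After a translation, $0\in Q$. The set $Q'=\{v\in Q:\sigma(\mathcal E_v)\ge c\delta^\eps\}$ has $\eta(Q')\ge c\delta^\eps\Lambda$.

Let $\xi$ have law $\eta$ conditioned on $Q'$. Given $\xi$, let the $\theta_i$ be independent with law $\sigma$ conditioned on $\mathcal E_\xi$. This sequence is admissible, and $\PP(\xi\in B(v,r))\le e^{o(\ell)}r^\alpha/\Lambda$ for $r\ge\delta^2$. Hence $H_i=H([\xi]_{\delta^i})$ satisfies
\begin{equation}\label{eq:Hi}
H_i\ge i\alpha\ell+\log\Lambda-o(\ell)\qquad(i=1,2).
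\end{equation}

Put $Y=[\Ad(a_\ell u(\theta_1))\xi]_\delta$ and fix $\theta_1$. For each possible value of $Y$, the preimage of its $\delta$-neighbourhood has $\eta$-mass more than $\delta^{\alpha+\eps}$ inside $Q^*$. These preimages have bounded overlap. So $Y$ takes $O(\Lambda\delta^{-\alpha-\eps})$ values, and
\begin{equation}\label{eq:upper}
H(Y\mid\theta_1)\le\alpha\ell+\log\Lambda+o(\ell).
\end{equation}

On the other hand, $Y$ determines $Y_1=[\Pi_1(\theta_1)\xi]_\delta$ and $Y_2=[\Pi_2(\theta_1)\xi]_{\delta^2}$ up to boundedly many choices. In the same sense, $Z=[\xi]_\delta$ and $\theta_1$ determine $Y_1$. By the chain rule, Lemma \ref{lem:sub} and \eqref{eq:Hi},
\begin{align*}
H(Y\mid\theta_1)&\ge H(Y_1\mid\theta_1)+H(Y_2\mid Z,\theta_1)-O(1)\\
&\ge(1-\beta)H_1+\beta(H_2-H_1)-o(\ell)\\
&\ge\alpha\ell+(1-\beta)\log\Lambda-o(\ell).
\end{align*}
The last line uses $1-2\beta>0$. Comparing with \eqref{eq:upper} and using $\Lambda\ll1$ gives $\log\Lambda=o(\ell)$. Every inequality used in this chain is then an equality up to $o(\ell)$. In particular $H_1=\alpha\ell+o(\ell)$ and $H(Y_1\mid\theta_1)=(1-\beta)\alpha\ell+o(\ell)$. This contradicts Lemma \ref{lem:super}.
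\end{proof}

\section{Equidistribution for equal weights}\label{sec:equal}

We now prove the statement to which the cone upgrade will be applied.

\begin{prop}\label{prop:equal}
There is $\delta_1>0$ such that, for all $\sigma\in\cF$, $x\in\X$, $T\ge0$ and $f\in C_c^\infty(\X)$,
\[
\int f(a_Tu(\theta)x)\,d\sigma(\theta)=\mu(f)+O\bigl(\hgt(x)e^{-\delta_1T}\|f\|_{C^l}\bigr).
\]
\end{prop}

Let $\eta_t$ be the law of $y_t$. It is finitely supported and depends on $\sigma$ and $x$. Call $\alpha>0$ \emph{attainable} if there is $c>0$ with the following property. For all large $s$, all $\sigma\in\cF$, all $x$ with $\hgt(x)\le e^{cs}$ and all $t\in[s/c,cs^2]$, there is a measure $\eta'\le\eta_t$ with
\[
\eta'(\X)\ge1-e^{-cs},\qquad\eta'(B(z,e^{-s}))\le e^{-\alpha s}\quad(z\in\X).
\]
The property persists when $\alpha$ or $c$ is decreased. The upper bound on $t$ ensures that $\sigma_t$ takes only $s^{O(1)}$ values.

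\begin{lem}\label{lem:initial}
Some $\alpha>0$ is attainable.
\end{lem}

\begin{proof}
Put $\ell=s/2$ and $b=\kappa_0/(4dD)$, and assume $c\le b/2$. By Proposition \ref{prop:nondiv}, the atoms of $\cP_{t-\ell}$ on which $y=y_{t-\ell}$ has height above $e^{bs}$ have total mass $O(e^{-\kappa_1bs/2})$. Discard them, and condition on one of the others.

By \eqref{eq:markov}, $y_t=a_\ell\gamma y$, where $\gamma=k'^{-1}u(B')$ lies in a fixed compact set. By \eqref{eq:inj} this set is covered by $O(e^{bdDs})$ pieces on which $\gamma\mapsto\gamma y$ is an isometry. If $y_t\in B(z,e^{-s})$, then $\gamma y\in B(a_\ell^{-1}z,e^{-s/2})$. In each piece, this confines $\gamma$ to a set of diameter $O(e^{-s/2})$.

Now $B'$ is a Lipschitz function of $\gamma$, and $|\theta'-B'|\ll e^{-s/2}$. So $\theta'$ lies in one of $O(e^{bdDs})$ balls of radius $O(e^{-s/2})$. This has probability $O(e^{-\kappa_0s/4})$. Thus $\kappa_0/5$ is attainable.
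\end{proof}

\begin{lem}\label{lem:boot}
Every $\alpha\in(0,D)$ is attainable.
\end{lem}

\begin{proof}
Suppose that the supremum $\alpha_*$ of the attainable exponents is less than $D$. It is positive by Lemma \ref{lem:initial}. Let $\eps$ be given by Proposition \ref{prop:linear} for $\alpha_*$. Choose an attainable $\alpha>\alpha_*-\eps/100$, with constant $c$. We show that $\alpha_*+\eps/20$ is attainable with a sufficiently small constant $c'$. Put
\[
\ell=s/10,\qquad\delta=e^{-\ell},\qquad\rho=e^{-s},\qquad R=e^{-4s/5}.
\]

\smallskip\noindent\textbf{Step 1: The measure at time $t-\ell$.}
For small $c'$, the attainability of $\alpha$ applies at time $t-\ell$ for every integer $s'\in[s/2,2s]$. Take the minimum of the resulting measures, and restrict it to $\{\hgt\le e^{s/(10d)}\}$. This gives $\eta'\le\eta_{t-\ell}$ with
\begin{equation}\label{eq:frost}
\eta'(B(z,r))\ll r^\alpha\qquad(e^{-3s/2}\le r\le R).
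\end{equation}
By Proposition \ref{prop:nondiv}, the mass lost is exponentially small in $s$.

Split $\eta_{t-\ell}$ according to the value $\tau$ of $\sigma_{t-\ell}$. Multiplying each part by the density of $\eta'$ gives $\eta'=\sum_\tau\eta'_\tau$. By \eqref{eq:markov},
\begin{equation}\label{eq:push}
\eta_t\ge\sum_\tau\int(\gamma_{\tau,\omega})_*\eta'_\tau\,d\PP(\omega),\qquad
\gamma_{\tau,\omega}=h_{\tau,\omega}\,a_\ell u(\theta^\tau(\omega)),
\end{equation}
with $h_{\tau,\omega}$ in a fixed compact set.

\smallskip\noindent\textbf{Step 2: Linearisation.}
Choose a maximal $R$-separated set $\{z_i\}\subset\supp\eta'$, and divide $\supp\eta'$ into cells $C_i\subset B(z_i,R)$. By \eqref{eq:inj}, a set of diameter at most $R$ meets $O(1)$ cells. Write the points of $C_i$ as $\exp(v)z_i$ with $|v|\ll R$. Let $\eta_{\tau,i}$ be the resulting lift of $\eta'_\tau|_{C_i}$ to $\g$.

Let $\gamma=ha_\ell u(\theta)$ be as in \eqref{eq:push}. Suppose that it maps the points with coordinates $v,v'$ into one ball of radius $\rho$. Then $\gamma\exp(v')z_i=\exp(\zeta)\gamma\exp(v)z_i$ with $|\zeta|\ll\rho$. Since $|\Ad(\gamma^{-1})\zeta|\ll e^\ell\rho\le R$, injectivity gives $\exp(v')=\exp(\Ad(\gamma^{-1})\zeta)\exp(v)$. Hence $v'-v=\Ad(\gamma^{-1})\zeta+O(R^2)$. As $e^\ell R^2\le\rho$, we obtain
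\begin{equation}\label{eq:lin}
|\Ad(a_\ell u(\theta))(v'-v)|\le C_1\rho
\end{equation}
for a fixed $C_1$.

\smallskip\noindent\textbf{Step 3: The gain.}
Dilate $\g$ by $\delta/(C_1\rho)$, so that \eqref{eq:lin} reads $v'\in v+\mathcal B_\theta$. By \eqref{eq:frost}, the dilated $\eta_{\tau,i}$ gives a ball of radius $r\in[\delta^2,1]$ mass at most $Mr^{\alpha_*}$, where
\[
M\asymp(\rho/\delta)^\alpha\delta^{-2(\alpha_*-\alpha)}.
\]
Apply Proposition \ref{prop:linear} to this measure divided by $M$, with $\sigma=\tau$. Remove the exceptional pairs $(v,\theta)$ from \eqref{eq:push}. Summed over $\tau$ and $i$, this costs mass at most $\delta^\eps$.

The preimage of a ball of radius $\rho$ under $\gamma_{\tau,\omega}$ meets $O(1)$ cells. By \eqref{eq:lin}, the mass that remains in each of them is at most $M\delta^{\alpha_*+\eps}$. Now integrate over $\omega$ and sum over $\tau$. What remains of \eqref{eq:push} gives each ball of radius $\rho$ mass at most
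\[
s^{O(1)}\rho^\alpha\delta^{\eps-(\alpha_*-\alpha)}\le\rho^{\alpha_*+\eps/20}
\]
for large $s$. This contradicts the definition of $\alpha_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equal}]
Assume $\|f\|_{C^l}=1$. For $k\in K$, $\tau\in\cF$ and $\ell=s/2$, put
\[
F_{k,\tau}(y)=\int f(ka_\ell u(\theta)y)\,d\tau(\theta)-\mu(f).
\]
This function is $O(e^\ell)$-Lipschitz in $y$ and $O(1)$-Lipschitz in $k$. By \eqref{eq:mix} and Lemma \ref{lem:poly},
\[
\|F_{k,\tau}\|_{L^2(\mu)}^2\ll\iint(1+e^\ell|\theta-\theta'|)^{-\delta_0}\,d\tau(\theta)\,d\tau(\theta')\ll e^{-2\delta_2s}
\]
for a fixed $\delta_2\in(0,1/2)$.

Put $b=\delta_2/(2D+2)$. By Lemma \ref{lem:boot}, $D-b$ is attainable with some constant $c\le1/(20d)$. Define $s$ by $T=t+\ell$ with $t=s/c$. We may assume that $s$ is large and $\hgt(x)\le e^{cs}$. Otherwise the claim is trivial, provided $\delta_1$ is small.

Take the measure $\eta'\le\eta_t$ given by attainability, and restrict it to $\{\hgt\le e^{s/(10d)}\}$. The total mass lost is exponentially small in $s$. Comparing $|F_{k,\tau}|$ with its averages over balls of radius $e^{-s}$ gives
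\[
\int|F_{k,\tau}|\,d\eta'\ll e^{bs}\|F_{k,\tau}\|_{L^1(\mu)}+e^{\ell-s}\ll e^{(b-\delta_2)s}.
\]

By \eqref{eq:absorb}, the error to be estimated is $\EE F_{k_t,\sigma_t}(y_t)$. Choose an $e^{-bs}$-net in $K$ with $O(e^{bDs})$ elements. Up to $O(e^{-bs})$, we may bound $|F_{k_t,\sigma_t}|$ by the maximum of $|F_{k,\tau}|$ over this net and over the $s^{O(1)}$ values of $\sigma_t$. This maximum is at most $2$. The error is therefore
\[
\ll e^{-bs}+(1-\eta'(\X))+s^{O(1)}e^{(bD+b-\delta_2)s}.
\]
This is exponentially small in $s\asymp T$.
\end{proof}

\section{Cone upgrade and decorrelation}\label{sec:cone}

Both parts of Theorem \ref{thm:equi} follow from the next estimate. Its proof is the argument of \cite[\S4]{AG}, applied to the decomposition of Lemma \ref{lem:decomp}.

\begin{prop}\label{prop:cone}
Let $\theta=\theta^\nu(\omega)$. For $g\in A_\nu$, $\ell\ge0$, $x\in\X$ and $f\in C_c^\infty(\X)$,
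\[
\EE\Bigl|\EE\bigl[f(a_\ell gu(\theta)x)\mid\cP_g\bigr]-\mu(f)\Bigr|\ll\hgt(x)e^{-\kappa_1\delta_1\ell}\|f\|_{C^l}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:absorb}, the conditional expectation equals $\int f(k_ga_\ell u(\theta')y_g)\,d\sigma_g(\theta')$. Apply Proposition \ref{prop:equal} to $f\circ k_g$ at the base point $y_g$. The difference from $\mu(f)$ is
\[
\ll\min\{1,\hgt(y_g)e^{-\delta_1\ell}\}\|f\|_{C^l}\le\hgt(y_g)^{\kappa_1}e^{-\kappa_1\delta_1\ell}\|f\|_{C^l}.
\]
Now take expectations and use Proposition \ref{prop:nondiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
For $0\le\ell\le\lfloor\bt\rfloor$, the element $g=a_\ell^{-1}g_\bt$ lies in $A_\nu$. Proposition \ref{prop:cone} with $\ell=\lfloor\bt\rfloor$ gives \eqref{eq:single}.

Estimate \eqref{eq:double} is trivial for $\Delta\le0$. Otherwise take $\ell=\min\{\lfloor\bt\rfloor,\Delta/2\}$. By \eqref{eq:decomp}, the $(i,j)$-th entry of $\theta-B_g$ is $O(e^{\ell-t_i-t_{m+j}})$. So $|g_{\bt'}\cdot(\theta-B_g)|\ll e^{\ell-\Delta}\le e^{-\ell}$, and
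\[
f'(g_{\bt'}u(\theta)x')=f'(g_{\bt'}u(B_g)x')+O(e^{-\ell}\|f'\|_{C^1}).
\]
The main term is $\cP_g$-measurable. Substitute it in both integrals of \eqref{eq:double}, condition on $\cP_g$, and apply Proposition \ref{prop:cone}.
\end{proof}

\section{The convergence case}\label{sec:conv}

In this section we prove Theorem \ref{thm:count}(1) and prepare for part (2). The division of the indices into three ranges follows \cite{BHZ2,AG}.

Choose $\lambda>0$ with $\psi_i\le\psi^\lambda$ and $w_j\ge\lambda$ for all $i,j$. Let $T\in(1,\infty]$. For integers $k\ge0$ with $e^k<T$, put
\[
\mathcal D_k=\{(y,q)\in\R^m\times\R^n:e^k\le\|q\|_\bw<\min\{e^{k+1},T\},\ |y_i|\le\psi_i(\|q\|_\bw)\text{ for all }i\}.
\]
Let $x_\theta=u(\theta)\Z^d$ and $n_k(\theta)=\#(x_\theta\cap\mathcal D_k)$. Then $\cN_T=\sum_kn_k$ and $V(T)=\sum_k\vol\mathcal D_k$. All estimates below are uniform in $T$. Define
\[
b_k=e^k\psi(e^k),\qquad r_{k,i}=\frac{\log\psi_i(e^k)}{\log\psi(e^k)}\ge\lambda,
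\]
\[
g_k=\diag(e^{kr_{k,1}},\dots,e^{kr_{k,m}},e^{-kw_1},\dots,e^{-kw_n}).
\]
Under either hypothesis of the theorem, $g_k=g_\bt\in A_\nu$ with $\lfloor\bt\rfloor\ge\lambda k$. For real $\tau$, the set $g_k^{1+\tau}\mathcal D_k$ lies in the box
\begin{equation}\label{eq:box}
|y_i|\le(b_ke^{\tau k})^{r_{k,i}},\qquad|q_j|\le e^{(1-\tau k)w_j}.
\end{equation}

Fix $\gamma>0$, small in terms of $d$, $l$, $\lambda$ and $\delta_*$. Call $k$ \emph{small} if $b_k<e^{-\gamma k}$, \emph{large} if $b_k>e^{\gamma k}$, and \emph{intermediate} otherwise. Proposition \ref{prop:nondiv} and the Borel--Cantelli lemma show that, for almost every $\theta$ and all but finitely many $k$,
\begin{equation}\label{eq:height}
\hgt(g_k^{1+\tau}x_\theta)\le k^{2/\kappa_1}\qquad(\tau=0,\pm\gamma/2).
\end{equation}
For small $k$ and $\tau=\gamma/2$, the box \eqref{eq:box} has diameter $O(e^{-\gamma\lambda k/2})$. By \eqref{eq:height}, the small indices contribute $O_\theta(1)$ to $\cN_T(\theta)$. They contribute $O(1)$ to $V(T)$.

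Call a set \emph{solid} if, together with a point, it contains all points whose coordinates are no larger in modulus. Each $g_k^{1+\tau}\mathcal D_k$ is a difference of two solid subsets of the box \eqref{eq:box}. To see this, replace $\psi_i(\|q\|_\bw)$ by $\psi_i(\max\{\|q\|_\bw,e^k\})$ in the definition.

\begin{lem}\label{lem:solid}
Let $S\subset\prod_i[-L_i,L_i]$ be solid and $0<\eps\le\min_iL_i$. The $\eps$-neighbourhood of $\partial S$ has volume $O(\eps\prod_iL_i/\min_iL_i)$.
\end{lem}

\begin{proof}
By symmetry we work in the positive orthant. Put $e=(1,\dots,1)$. If $z$ is at distance less than $\eps$ from $\partial S$, then the positive part of $z-\eps e$ lies in $S$, while $z+\eps e$ does not. So each line parallel to $e$ meets the neighbourhood in length $O(\eps)$. The lines that meet it fill a cross-section of area $O(\prod_iL_i/\min_iL_i)$.
\end{proof}

\begin{lem}\label{lem:smooth}
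Let $k$ be intermediate, and let $\Phi_k$ be the Siegel transform of the indicator of $g_k\mathcal D_k$. There are non-negative $F_k^\pm\in C_c^\infty(\X)$ such that $F_k^-\le\Phi_k\le F_k^+$ on $\{\hgt\le e^{\gamma k}\}$ and
\[
\|F_k^\pm\|_{C^l}\ll e^{C\gamma k},\qquad\|F_k^\pm-\Phi_k\|_{L^2}\ll e^{-3d\gamma k},\qquad\|\Phi_k\|_{L^2}\ll e^{d\gamma k},
\]
where $C=C(d,l)$.
\end{lem}

\begin{proof}
Put $L=e^{1+\gamma k}$ and $\eps=e^{-20d\gamma k}$. Then $g_k\mathcal D_k\subset[-L,L]^d$. Mollification and Lemma \ref{lem:solid} give smooth functions $0\le f^-\le\one_{g_k\mathcal D_k}\le f^+\le1$, supported in $[-2L,2L]^d$, with $\int(f^+-f^-)\ll\eps L^d$. Their derivatives up to order $l$ are $O(\eps^{-l})$.

Convolve the indicator of $\{\hgt\le2/\eps\}$ with a fixed bump function on $G$. This gives $0\le\chi\le1$ with $\|\chi\|_{C^l}\ll1$, equal to $1$ on $\{\hgt\le1/\eps\}$ and to $0$ on $\{\hgt>4/\eps\}$. Set $F_k^\pm=\chi\widehat{f^\pm}$. A lattice in $\supp\chi$ has $O((L/\eps)^d)$ points in $[-2L,2L]^d$, which gives the first bound.

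Covering $[-L,L]^d$ by unit cubes gives $\Phi_k\ll L^d(1+\widehat\one_{[-1,1]^d})$. So $\|\Phi_k\|_{L^{5/2}}\ll L^d$, which gives the third bound. Finally, $\mu\{\hgt>1/\eps\}\ll\eps^d$ by Siegel's formula. H\"older's inequality and \eqref{eq:rogers} yield
\[
\|F_k^\pm-\Phi_k\|_{L^2}\le\|\widehat{f^+}-\widehat{f^-}\|_{L^2}+\|(1-\chi)\Phi_k\|_{L^2}\ll(\eps L^d)^{1/2}+L^d\eps^{d/10}\ll e^{-3d\gamma k}.\qedhere
\]
\end{proof}

For intermediate $k$, put $Y_k^\pm(\theta)=F_k^\pm(g_kx_\theta)$. Let $S_T^\pm$ be the sum of the $Y_k^\pm$ over these $k$. By \eqref{eq:height}, for almost every $\theta$,
\begin{equation}\label{eq:sandwich}
S_T^--O_\theta(1)\le\sum_{k\text{ intermediate}}n_k\le S_T^++O_\theta(1).
\end{equation}
Since $\gamma$ is small, \eqref{eq:single} and Lemma \ref{lem:smooth} give
\begin{equation}\label{eq:mean}
\nu(Y_k^\pm)=\mu(F_k^\pm)+O(e^{(C\gamma-\delta_*\lambda)k})=\vol\mathcal D_k+O(e^{-\gamma k}).
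\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:count}(1)]
Take $T=\infty$. Since $\psi$ is monotone and summable, $b_k\to0$. So only finitely many indices are large. The small ones contribute $O_\theta(1)$. By \eqref{eq:mean}, $\nu(S_\infty^+)\ll V(\infty)+1<\infty$. Thus $S_\infty^+$ is finite almost everywhere, and \eqref{eq:sandwich} finishes the proof.
\end{proof}

\section{The divergence case}\label{sec:div}

We keep the notation of Section \ref{sec:conv} and assume that $V(T)\to\infty$. The large indices are handled by counting lattice points, and the intermediate ones by a variance estimate.

\begin{lem}\label{lem:large}
For almost every $\theta$,
\[
\sum_{k\text{ large}}|n_k(\theta)-\vol\mathcal D_k|\ll_\theta1+V(T)^{1-\gamma\lambda/6}.
\]
\end{lem}

\begin{proof}
Take $\tau=-\gamma/2$. The box \eqref{eq:box} has volume $O(b_k)$, and its sides are at least $e^{\gamma\lambda k/2}$. By \eqref{eq:height} and Minkowski's second theorem, for all but finitely many $k$ the lattice $g_k^{1+\tau}x_\theta$ has a fundamental parallelepiped of diameter $k^{O(1)}$. Only translates of it that meet the boundary of $g_k^{1+\tau}\mathcal D_k$ contribute to the error. Lemma \ref{lem:solid} and $b_k\le e^k$ give
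\[
|n_k(\theta)-\vol\mathcal D_k|\ll b_ke^{-\gamma\lambda k/3}\le b_k^{1-\gamma\lambda/6}e^{-\gamma\lambda k/6}.
\]
For $k\ge1$, monotonicity gives $b_k\ll V(e^k)\le V(T)$. Summing over $k$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:var}
The variance of $S_T^\pm$ with respect to $\nu$ is $O(V(T)+1)$.
\end{lem}

\begin{proof}
Fix the sign and omit it. Let $k'\le k$ be intermediate. We have
\[
|kr_{k,i}+\log\psi_i(e^k)|=r_{k,i}|\log b_k|\le\gamma k,
\]
and similarly for $k'$. Since $\psi_i$ is non-increasing, $kr_{k,i}-k'r_{k',i}\ge-2\gamma k$. These $m$ differences have sum $k-k'$. Hence
\begin{equation}\label{eq:gap}
-2\gamma k\le kr_{k,i}-k'r_{k',i}\le k-k'+2m\gamma k.
\end{equation}

\smallskip\noindent\textbf{Case 1: $k-k'\ge\sqrt\gamma\,k$.}
By \eqref{eq:gap}, the pair $g_k,g_{k'}$ has $\Delta\ge(\lambda\sqrt\gamma-2\gamma)k\ge\lambda\sqrt\gamma\,k/2$. Theorem \ref{thm:equi} gives
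\[
|\Cov_\nu(Y_k,Y_{k'})|\ll e^{(2C\gamma-\delta_*\lambda\sqrt\gamma/2)k}\le e^{-\gamma k}.
\]

\smallskip\noindent\textbf{Case 2: $k-k'<\sqrt\gamma\,k$.}
Now $k'\ge k/2$. By \eqref{eq:gap}, the function $F_k\cdot(F_{k'}\circ g_{k'}g_k^{-1})$ has $C^l$-norm $\ll e^{O(\sqrt\gamma k)}$. Apply \eqref{eq:single} to this function and to $F_k$ and $F_{k'}$. Then use the $L^2$-bounds of Lemma \ref{lem:smooth}. For small $\gamma$ we obtain
\begin{align*}
\Cov_\nu(Y_k,Y_{k'})&=\Cov_\mu(F_k\circ g_k,F_{k'}\circ g_{k'})+O(e^{-\gamma k})\\
&=\Cov_\mu(\widehat\one_{\mathcal D_k},\widehat\one_{\mathcal D_{k'}})+O(e^{-\gamma k}).
\end{align*}

The errors in the two cases have bounded sum over $k'\le k$. By \eqref{eq:rogers}, the last covariance is non-negative for every pair of indices. So the main terms add up to at most the variance of the Siegel transform of the indicator of the disjoint union $\bigcup_k\mathcal D_k$. That variance is $O(V(T))$.
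\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}(2)]
Choose $T_j$ with $V(T_j)=j^2$. By Lemma \ref{lem:var} and Chebyshev's inequality, $|S^\pm_{T_j}-\nu(S^\pm_{T_j})|>j^{8/5}$ has probability $O(j^{-6/5})$. Almost surely this happens for only finitely many $j$. Combine this with \eqref{eq:sandwich}, \eqref{eq:mean}, Lemma \ref{lem:large} and the bound for the small indices. We get
\[
\cN_{T_j}(\theta)=V(T_j)+O_\theta\bigl(V(T_j)^{1-c}\bigr),\qquad c=\min\{1/5,\gamma\lambda/6\}.
\]
Both $\cN_T$ and $V(T)$ are non-decreasing in $T$, and $V(T_{j+1})-V(T_j)\ll V(T_j)^{1/2}$. The estimate therefore holds for all large $T$.
\end{proof}

\end{document}
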